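\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\Dt}{\widetilde{D}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{theorem}[pro]{Theorem}

\begin{document}

\title[Decompletion for Lie groups acting on $k((t))$]
{On the decompletion problem for $p$-adic Lie groups of automorphisms of $k((t))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a compact $p$-adic Lie group acting on $k((t))$ has, on its
open pro-$p$ subgroups, the same cohomology on $k((t))$ as on the completed
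perfection. This happens exactly when the ramification breaks of some element
grow like $p^n$. For finite $k$ and a faithful action, the Lie algebra must then
be one-dimensional or quaternionic. It follows that the vanishing statement to
which Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou reduce strong
chromatic splitting in coheight one is false at every height $h\geq 3$ and
every prime.
\end{abstract}

\maketitle

This paper compares the continuous cohomology of a local field of characteristic
$p$ with that of its completed perfection, for the action of a $p$-adic Lie group.

Let $k$ be a perfect field of characteristic $p>0$, let $K=k((t))$, and let
$\Kt$ be the completion of $\bigcup_r K^{1/p^r}$. Suppose that a compact
$p$-adic Lie group $G$ acts continuously on $K$ by $k$-automorphisms. The groups
$H^*(G,\Kt)$ can often be computed by perfectoid methods, while the groups needed
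in applications are $H^*(G,K)$. The \emph{decompletion problem} asks when the
two agree, and more generally when
\begin{equation}\label{dec}
H^*(G,D)\longrightarrow H^*(G,D\otimes_K\Kt)
\end{equation}
is bijective for an \'etale $(\varphi,G)$-module $D$ over $K$. For the
cyclotomic action of $\Z_p^\times$ the answer is positive, by the estimates of
F.~Cherbonnier and P.~Colmez \cite{CC} and of L.~Herr \cite{He}, which are
analogues of those of Tate \cite{Ta}.

The problem has recently appeared in homotopy theory, where the Morava
stabilizer group of height $h$ acts on $K=k((u_{h-1}))$ and on a line $\omega$
over $K$. T.~Barthel, L.~Mann, R.~Ray, T.~Schlank, A.~Senger, J.~Weinstein and
X.~Zhou \cite{B+} carry out the perfectoid computation. They reduce the strong
form of Hopkins' chromatic splitting conjecture in coheight one to the statement
\begin{equation}\label{van}
H^*\big(U,(\Kt/K)\otimes_K\omega^{\otimes m}\big)=0\quad\text{for all }m\in\Z,
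\end{equation}
where $U$ is a uniform normal subgroup of the stabilizer group, and they study
this statement for uniform groups acting through the Nottingham group
\cite[\S 6.4]{B+}. They obtain the strong splitting for $h=2$ and $p$ odd.

Here we solve the decompletion problem for all pro-$p$ Lie groups. Put
$i(g)=v(g(t)-t)-1$, and say that $\gamma$ has \emph{height one} if
$i(\gamma)\geq1$ and $i(\gamma^{p^n})=O(p^n)$. For $G$ pro-$p$ and $D\neq0$ we
prove that (\ref{dec}) is bijective if and only if $G$ contains an element of
height one (theorem \ref{main}). We then prove that, for finite $k$, this forces
the image of $G$ in $\Aut(K)$ to have Lie algebra $\Q_p$ or the trace zero part
of the quaternion division algebra (theorem \ref{class}). Thus the cyclotomic
action and the stabilizer group of height two already show all the Lie algebras
for which decompletion is possible. In particular (\ref{van}) is false for every
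$h\geq3$ and every $p$, for each single $m$, and for every closed pro-$p$
subgroup $U$ (theorem \ref{morava}). This does not disprove the splitting
conjecture, for which (\ref{van}) is only a sufficient condition.

The sufficiency of height one is a general form of the positive results quoted
above, and its proof uses an idea of K.~Kedlaya \cite{Ked}. The new parts are
the necessity and the classification. Earlier negative results concern
particular towers, such as L.~Fourquaux's work on the absence of normalized
traces for Lubin--Tate extensions \cite{Fo}. L.~Berger and S.~Rozensztajn
\cite{BR} recover a field of norms inside its completed perfection, which is
decompletion in a different, non-cohomological sense.

Section \ref{prelim} collects the tools. In section \ref{comp} we show that
vanishing of the cohomology of $D/\varphi D$ makes a lattice in it an Iwasawa
module of dimension one, which bounds the ramification filtration, and we prove
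the converse. Section \ref{groups} contains the classification, followed by the
examples and a comparison with \cite{B+}.

\section{Some Ramification Theory and Iwasawa Theory}\label{prelim}

Cohomology always means continuous cohomology. Subspaces and quotients of valued
vector spaces carry the induced valuations, all denoted by $v$. The \emph{order}
of an additive operator $T$ is
\[
\ord T=\inf_{x\neq0}\big(v(Tx)-v(x)\big),
\]
and $T$ is \emph{bounded} if $\ord T>-\infty$. On a complete space, if $T$ has a
bounded inverse and $\ord T'+\ord T^{-1}>0$, then $T+T'$ has a bounded inverse.

\subsection{Ramification breaks}
For a continuous $k$-automorphism $g$ of $K$ we put
\[
a_g=g(t)-t,\qquad i(g)=v(a_g)-1,\qquad \theta_g=a_g\frac{d}{dt}.
\]
Continuity of the action of $G$ means that the ramification subgroups
$\{g: i(g)\geq N\}$ are open. Every element of a pro-$p$ subgroup has
$i(g)\geq1$. For $i(g)\geq 1$, Taylor's formula gives
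\begin{equation}\label{taylor}
\ord(g-1)=\ord\theta_g=i(g),\qquad \ord(g-1-\theta_g)\geq 2i(g).
\end{equation}
Since $g^p-1=(g-1)^p$, the sequence $i(g^{p^n})/p^n$ is non-decreasing. If
$\gamma$ has height one this sequence has a finite positive limit, and so
\begin{equation}\label{ratio}
(p+1)\,i(\gamma^{p^n})-i(\gamma^{p^{n+1}})\longrightarrow\infty .
\end{equation}

Let $1\leq i(g)<\infty$. The derivation $\theta_g$ has kernel $K^p$, and
$\theta_g^p$ is a derivation commuting with it. Hence
$\theta_g^p=b_g\theta_g$ with $b_g\in K^p$. By (\ref{taylor}), the operator
$g^p-1-\theta_g^p$ has order at least $(p+1)i(g)$. Therefore
\begin{equation}\label{power}
i(g^p)=\ord\theta_g^p=v(b_g)+i(g)
\quad\text{if }\min\big(i(g^p),\ord\theta_g^p\big)<(p+1)i(g).
\end{equation}

\subsection{\'Etale modules}
Let $q=p^f$ with $f\geq1$. An \emph{\'etale $(\varphi,G)$-module} is a finite
dimensional $K$-vector space $D$ with a continuous semilinear action of $G$ and
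an equivariant additive map $\varphi$, such that $\varphi(ax)=a^q\varphi(x)$ for
$a\in K$ and $\varphi D$ spans $D$. The basic example is $D=K$.

The map $\varphi$ extends to an equivariant automorphism of
$\Dt=D\otimes_K\Kt$. Let $v_0$ be the valuation on $\Dt$ given by a basis of
$D$. Since $v_0(\varphi x)-qv_0(x)$ is bounded, the limit
$v(x)=\lim q^{-n}v_0(\varphi^nx)$ exists. It is a $G$-invariant valuation, it
differs from $v_0$ by a bounded amount, and $v(\varphi x)=qv(x)$. We use this
valuation unless another is specified.

\begin{lemma}\label{matrix}
Let $1+B_g$ be the matrix of $g$ in a fixed basis of $D$. There is $C\geq0$ such
that for all $g$ in an open subgroup of $G$ we have $v(B_g)\geq i(g)-C$, and
$g-1$ has order at least $i(g)-C$ on $D$.
\end{lemma}
\begin{proof}
Let $P$ be the matrix of $\varphi$, and let $B^{(q)}$ denote the entrywise
$q$-th power. The relation $g\varphi=\varphi g$ reads
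\[
B_g\,g(P)=PB_g^{(q)}+P-g(P).
\]
Thus $v(B_g)\geq\min\big(qv(B_g),i(g)\big)-C_0$, where $C_0$ depends only on $P$.
For $g$ near $1$ we have $(q-1)v(B_g)>C_0$, so $v(B_g)\geq i(g)-C_0$. The second
assertion follows from this and (\ref{taylor}), after enlarging the constant.
\end{proof}

The inclusions $\varphi D\subset D\subset\Dt$ have continuous additive
retractions, so they give long exact cohomology sequences. In particular
(\ref{dec}) is bijective if and only if $H^*(G,\Dt/D)=0$. In the sequence
\[
0\rightarrow D/\varphi D\rightarrow\Dt/\varphi D\rightarrow\Dt/D\rightarrow0
\]
the last two terms are isomorphic by $\varphi$. For the total dimensions we get
\begin{equation}\label{twice}
\dim_kH^*(G,D/\varphi D)\leq 2\dim_kH^*(G,\Dt/D).
\end{equation}

\subsection{Passing to a deep subgroup}
We will work inside a deep ramification subgroup and return to $G$ through the
conjugation action on cohomology. For finite groups acting on $k[[t]]$ this
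reduction is used in \cite{Ko}.

\begin{lemma}\label{lhs}
Let $M$ be a topological $\F_p[G]$-module and $U$ an open normal subgroup. If
$H^*(U,M)=0$ then $H^*(G,M)=0$. The converse holds if $G/U$ is a $p$-group.
\end{lemma}
\begin{proof}
Use the Lyndon--Hochschild--Serre spectral sequence. For the converse, let $j$
be minimal with $H^j(U,M)\neq0$. Then $H^j(G,M)=H^j(U,M)^{G/U}$, and a finite
$p$-group has non-zero invariants on every non-zero $\F_p$-vector space.
\end{proof}

\subsection{Iwasawa algebras}
We recall some standard results. For uniform groups see \cite{DDMS}, for their
cohomology see \cite{La}, and for the dimension theory see \cite[\S5]{AB} and
\cite{Ve}.

The group $G$ has an open normal uniform subgroup. Let $U$ be any uniform group
of dimension $d$, with topological generators $g_1,\dots,g_d$. Then
$U_n=U^{p^n}$ is uniform, it is topologically generated by the $g_j^{p^n}$, and
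$[U,U_n]\subset U_{n+1}$. Let $\kappa$ be $k$ or $\F_p$, and let
$\Lambda=\kappa[[U]]$, with maximal ideal $\m$.

\begin{enumerate}
\item[(I)] $\Lambda$ is Noetherian, and its $\m$-adic graded ring is the
polynomial ring on the classes of the $g_j-1$. In particular $\m^{dp^n}$
annihilates $\kappa[U/U_n]$.
\item[(II)] $\kappa$ has a finite minimal free resolution $P_\bullet$, and
$H^*(U,\kappa)$ is the exterior algebra on $\Hom(U/U_1,\kappa)$. The group
$\Ext^j_\Lambda(\kappa,\Lambda)$ is $\kappa$ for $j=d$ and is zero otherwise.
\item[(III)] Let $N\neq0$ be a finitely generated module. For large $r$ the
function $\dim_\kappa N/\m^rN$ is a polynomial in $r$, of degree
$\delta(N)\leq d$. The right module $\Ext_\Lambda^{d-\delta(N)}(N,\Lambda)$ is
non-zero and has the same $\delta$ as $N$.
\end{enumerate}

Let $M$ be a complete valued $\kappa$-vector space with a continuous isometric
action of $U$. Then $M$ is a $\Lambda$-module, the elements of $\Lambda$ have
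order $\geq0$, and $\Hom_\Lambda(P_\bullet,M)$ computes $H^*(U,M)$. Indeed, this
holds for the discrete modules $M/\{v\geq w\}$, and both this complex and the
complex of continuous cochains are limits of surjective towers in $w$. By (II),
the dual of $P_\bullet$ is a free resolution of the right module $\kappa$, so
\begin{equation}\label{tor}
H^j(U,M)\cong\Tor^\Lambda_{d-j}(\kappa,M).
\end{equation}

\section{Computing $H^*(G,D/\varphi D)$}\label{comp}

\subsection{Small cohomology bounds the ramification}

\begin{pro}\label{nec}
Let $M''\subsetneq M'$ be $G$-stable $K^q$-subspaces of an \'etale module $D$,
and let $M=M'/M''$. Let $U\subset G$ be an open uniform subgroup of dimension
$d$, with topological generators $g_1,\dots,g_d$. If $\dim_kH^*(U_n,M)$ is
finite and bounded for $n\geq0$, then one of the $g_j$ has height one.
\end{pro}
\begin{proof}
Let $\Lambda=k[[U]]$ and consider the exact sequence of $\Lambda$-modules
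\[
0\rightarrow M^+\rightarrow M\rightarrow M^-\rightarrow0,
\qquad M^+=\{x: v(x)\geq0\}.
\]
Here $M^+$ is a non-zero free $k[[t^q]]$-module of finite rank, so it is linearly
compact over $k$. The quotient $M^-$ has countable dimension over $k$ and is a
union of $\Lambda$-modules of finite length.

We first show that $M^+$ is finitely generated over $\Lambda$. In the exact
sequence
\[
\Tor_1^\Lambda(k,M^-)\rightarrow M^+/\m M^+\rightarrow\Tor_0^\Lambda(k,M)
\]
the left term has at most countable dimension, and the right term has finite
dimension by (\ref{tor}). The subspace $\m M^+=\sum_j(g_j-1)M^+$ is a continuous
image of a linearly compact space, so it is closed. Thus $M^+/\m M^+$ is a
product of copies of $k$. An infinite product has uncountable dimension, so this
product is finite. The topological Nakayama lemma gives the claim.

Next we show that $\delta(M^+)\leq1$. Let $E$ be the continuous $k$-dual of
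$\Lambda$, viewed as a right module. It is the union of the modules of functions
on $U/U_n$, which are isomorphic to $k\otimes_{k[[U_n]]}\Lambda$. By Shapiro's
lemma and (\ref{tor}), the space $\Tor_j^\Lambda(E,M)$ is a direct limit of
spaces isomorphic to $H^{d-j}(U_n,M)$. It is therefore finite dimensional.

For a finitely generated module $N$, a resolution by finite free modules shows
that $\Tor_j^\Lambda(E,N)$ is the continuous dual of $\Ext^j_\Lambda(N,\Lambda)$.
By (II) this vanishes when $N$ has finite length and $j\neq d$. Passing to the
union, $\Tor_j^\Lambda(E,M^-)=0$ for $j\neq d$. It follows that
\[
\Tor_j^\Lambda(E,M^+)\hookrightarrow\Tor_j^\Lambda(E,M)\qquad\text{for }j\leq d-2.
\]
So $\Ext^j_\Lambda(M^+,\Lambda)$ is finite dimensional for all $j\leq d-2$. By
(III) this excludes $\delta(M^+)\geq2$.

Now (I) gives the following bound for the coinvariants:
\[
\dim_k(M^+)_{U_n}\leq\dim_kM^+/\m^{dp^n}M^+=O(p^n).
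\]
Put $i_n=\min_{g\in U_n}i(g)=\min_j i(g_j^{p^n})$. By lemma \ref{matrix}, for
large $n$ the group $U_n$ acts trivially on $M^+/t^{qw}M^+$ whenever
$qw\leq i_n-C$. This quotient has dimension at least $w$. Hence $i_n=O(p^n)$.
The $d$ sequences $i(g_j^{p^n})/p^n$ are non-decreasing and their minimum is
bounded, so one of them is bounded.
\end{proof}

\subsection{Inverting $\sigma-1$}

\begin{lemma}\label{ts}
Assume that $q=p$. There are an open subgroup $G'$ and a constant $C\geq0$ such
that $\sigma-1$ has a bounded inverse on $D/\varphi D$ whenever $\sigma\in G'$
and
\[
i(\sigma^p)<(p+1)\,i(\sigma)-pC.
\]
For $D=K$ we can take $G'=G$ and $C=0$.
\end{lemma}
\begin{proof}
Take $G'$ and $C$ from lemma \ref{matrix}, for a basis $e_1,\dots,e_r$. Write
$i=i(\sigma)$ and $i'=i(\sigma^p)$. Since $i'\geq pi$, the hypothesis gives
$pC<i<\infty$. The basis $\varphi(e_1),\dots,\varphi(e_r)$ identifies
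$D/\varphi D$ with $(K/K^p)^r$, and we may use the valuation of the latter space.
In this basis $\sigma$ has matrix $1+B_\sigma^{(p)}$, and
$v(B_\sigma^{(p)})\geq p(i-C)\geq2i-pC$. By (\ref{taylor}),
\[
\sigma-1=\theta_\sigma+T,\qquad\ord T\geq2i-pC>i,
\]
and hence
\[
(\sigma-1)^{p-1}=\theta_\sigma^{p-1}+T',\qquad\ord T'\geq pi-pC.
\]
For $x\in K$ the element $\theta_\sigma^{p-1}x-b_\sigma x$ is killed by
$\theta_\sigma$, so it lies in $K^p$. Thus $\theta_\sigma^{p-1}$ acts on $K/K^p$
as multiplication by $b_\sigma\in K^p$. By (\ref{power}) we have
$v(b_\sigma)=i'-i<pi-pC$. So $(\sigma-1)^{p-1}$ has a bounded inverse, and so
does $\sigma-1$.
\end{proof}

The next criterion is of a known type; see \cite{LS} for more precise results of
this kind.

\begin{cor}\label{crit}
If $i(\sigma^p)<(p+1)\,i(\sigma)$, then $\sigma$ has height one.
\end{cor}
\begin{proof}
We have $i(\sigma)\geq1$, so $\sigma$ defines a continuous action of $U=\Z_p$ on
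$K$. By lemma \ref{ts}, every $\sigma^{p^n}-1=(\sigma-1)^{p^n}$ is bijective on
$K/K^p$. Hence $H^*(U_n,K/K^p)=0$, and proposition \ref{nec} applies.
\end{proof}

\subsection{From one element to the whole group}
The subgroup generated by $\sigma$ need not be normal. As in \cite{Ked}, we
compare the action of $\sigma$ on the coefficients with its conjugation action on
cochains. We also keep track of bounds, in order to pass to the completion.

Consider complexes of valued groups whose differential $\partial$ has order
$\geq0$. Call such a complex \emph{$c$-exact} if every cocycle $x$ is of the form
$\partial y$ with $v(y)\geq v(x)-c$, where $c\geq0$. We need two remarks.

If a closed subcomplex is $c_1$-exact and the quotient is $c_2$-exact, then the
complex is $(c_1+c_2+\epsilon)$-exact for every $\epsilon>0$. To see this, solve
in the quotient, lift with a loss of at most $\epsilon$, and correct in the
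subcomplex.

The completion of a $c$-exact complex is exact. Indeed, if $x_n$ tends to a
cocycle $x$, then $\partial x_n=\partial z_n$ with $z_n\to0$. So $x$ is the limit
of the cocycles $x_n-z_n$. It is thus the sum of a series of cocycles tending to
zero, and we can solve term by term.

\begin{pro}\label{suf}
If $G$ contains an element of height one, then $H^*(G,\Dt/D)=0$ for every
\'etale module $D$.
\end{pro}
\begin{proof}
Let $F$ be the $p$-th power map of $K$. The sum $\bigoplus_{j<f}(F^j)^*D$ is an
\'etale module for $q=p$, and it contains $D$ as a $G$-stable direct summand. So
we may assume that $q=p$. Put $M=D/\varphi D$.

Let $W$ be an open normal uniform subgroup of $G$. Positive powers of an element
of height one have height one, so $W$ contains such an element. By (\ref{ratio})
and lemma \ref{ts}, there is $\sigma\in W$ such that $\sigma-1$ has an inverse on
$M$ of order $\geq-c$, for some $c\geq0$. By lemma \ref{matrix} we can choose $s$
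so large that, for $U=W^{p^s}$ and $\Lambda=\F_p[[U]]$, all elements of $\m$ have
order $\geq c+1$ on $M$. Let $P_\bullet$ be the minimal resolution of $\F_p$, and
write $C^\bullet(N)=\Hom_\Lambda(P_\bullet,N)$.

Choose a chain map $\alpha:P_\bullet\to P_\bullet$ lifting the identity of $\F_p$
and satisfying $\alpha(\lambda x)=(\sigma^{-1}\lambda\sigma)\alpha(x)$. Then
$(Sy)(x)=\sigma y(\alpha x)$ defines an endomorphism $S$ of $C^\bullet(N)$, which
induces the conjugation action of $\sigma$ on $H^*(U,N)$. The element $\sigma$
acts trivially on $U/U^p$, hence on $H^*(U,\F_p)=C^*(\F_p)$ by (II). So in bases
of the $P_j$ the matrices of $\alpha$ are the identity modulo $\m$. In the
corresponding coordinates $C^j(M)$ is a power of $M$, and
\[
S-1=(\sigma-1)+T,\qquad\ord T\geq c+1.
\]
Thus $S-1$ is an automorphism of the complex $C^\bullet(M)$ with bounded inverse.

On the other hand $u=\sigma^{p^s}$ lies in $U$. The chain map
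$x\mapsto u\,\alpha^{p^s}(x)$ is $\Lambda$-linear and lifts the identity, so it is
homotopic to the identity. It induces $S^{p^s}$. Hence
\[
(S-1)^{p^s}=S^{p^s}-1=\partial H+H\partial,
\]
where $H$ is given by matrices over $\Lambda$. A cocycle $x$ is then the
coboundary of $H(S-1)^{-p^s}x$. So $C^\bullet(M)$ is $c_0$-exact for some $c_0$.

Put $D_r=\varphi^{-r}D=D\otimes_KK^{1/p^r}$. The map $\varphi^r$ is a
$\Lambda$-isomorphism $D_r/D_{r-1}\to M$ which multiplies valuations by $p^r$.
Hence $C^\bullet(D_r/D_{r-1})$ is $c_0p^{-r}$-exact. By the first remark above,
with $\epsilon=p^{-r}$ at the $r$-th step, all the complexes $C^\bullet(D_r/D)$
are $(c_0+1)$-exact. So is their union, whose completion is $C^\bullet(\Dt/D)$.
Therefore $H^*(U,\Dt/D)=0$, and we conclude by lemma \ref{lhs}.
\end{proof}

\begin{theorem}\label{main}
Let $D\neq0$ be an \'etale $(\varphi,G)$-module and let $V$ be an open pro-$p$
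subgroup of $G$. The following are equivalent.
\begin{enumerate}
\item[(a)] The map $H^*(V,D)\to H^*(V,\Dt)$ is bijective.
\item[(b)] $H^*(V,D/\varphi D)=0$.
\item[(c)] $G$ contains an element of height one.
\item[(d)] $G$ contains an element $\sigma$ with $i(\sigma^p)<(p+1)\,i(\sigma)$.
\end{enumerate}
If they hold, then \textup{(a)} and \textup{(b)} hold for all open subgroups of
$G$. If they fail, then $\sup_n\dim_kH^*(U_n,\Dt/D)=\infty$ for every open
uniform subgroup $U$.
\end{theorem}
\begin{proof}
By (\ref{twice}), (a) implies (b). Assume (b), and let $U$ be an open normal
uniform subgroup of $V$. Lemma \ref{lhs} gives $H^*(U_n,D/\varphi D)=0$ for all
$n$, and proposition \ref{nec} gives (c). Condition (c) passes to open subgroups,
so by proposition \ref{suf} it implies (a) for each of them. Conditions (c) and
(d) are equivalent by (\ref{ratio}) and corollary \ref{crit}. The last assertion
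follows from (\ref{twice}) and proposition \ref{nec}.
\end{proof}

\section{Groups with an Element of Height One}\label{groups}

We will use the following theorem of Wintenberger \cite{W1}, \cite{W3}; see also
\cite{Ke2}. Let $k$ be finite. The field of norms functor is an equivalence
between totally ramified $\Z_p$-extensions $L/F$ of local fields with residue
field $k$, and pairs $(K,\Gamma)$ with $\Gamma\cong\Z_p$ a closed subgroup of
$\Aut_k(K)$. It preserves the lower ramification breaks. In particular, the
normalizer of $\Gamma$ in $\Aut_k(K)$ is identified with the group of continuous
automorphisms of $L$ which preserve $F$ and act trivially on $k$.

\begin{lemma}\label{norm}
Let $k$ be finite and let $\gamma\in\Aut_k(K)$ have height one. The closed
subgroup $\Gamma$ generated by $\gamma$ has finite index in its normalizer.
\end{lemma}
\begin{proof}
Let $L/F$ correspond to $(K,\Gamma)$, with upper breaks $u_0<u_1<\cdots$. Then
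\[
i(\gamma^{p^{n+1}})-i(\gamma^{p^n})=p^{n+1}(u_{n+1}-u_n).
\]
If $F$ had characteristic $p$, we would have $u_{n+1}\geq pu_n$ by
Artin--Schreier--Witt theory, and $\gamma$ would not have height one. So $F$ is a
finite extension of $\Q_p$. The normalizer modulo $\Gamma$ embeds in the finite
group $\Aut(F/\Q_p)$.
\end{proof}

The next lemma says that height one passes to elements which almost commute with
an element of height one.

\begin{lemma}\label{spread}
Suppose that $i(\sigma^p)<(p+1)\,i(\sigma)$. There is $j$ such that every
$g\in\Aut_k(K)$ with
\[
j\leq i(g)<\infty\qquad\text{and}\qquad i(\sigma g\sigma^{-1}g^{-1})\geq2i(g)
\]
has height one.
\end{lemma}
\begin{proof}
By lemma \ref{ts}, $\sigma-1$ has an inverse on $K/K^p$ of order $\geq-c$, for
some $c\geq0$. By corollary \ref{crit} and (\ref{ratio}), there is
$\tau=\sigma^{p^n}$ such that the numbers $j=i(\tau)$ and $e=i(\tau^p)-pj$ satisfy
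$0\leq e<j-c$. By (\ref{power}) we have $\ord\theta_\tau^p=pj+e$.

Let $g$ be as in the statement, and put $N=i(g)$ and $g'=\sigma g\sigma^{-1}$.
Then $a_{g'}-a_g=(g'g^{-1}-1)(gt)$ has valuation at least $2N+1$. By
(\ref{taylor}),
\[
\sigma(a_g)=(g'-1)(\sigma t)\equiv a_{g'}\frac{d\sigma t}{dt}
\equiv a_g\frac{d\sigma t}{dt}\pmod{t^{2N+1}}.
\]
Thus $\sigma(a_g)/a_g$ is congruent to the unit $d\sigma t/dt$ modulo $t^N$.
Since $\tau$ commutes with $\sigma$, the same holds for $\sigma(a_\tau)/a_\tau$
modulo $t^j$. So $u=a_g/a_\tau$ satisfies $v(\sigma u-u)\geq v(u)+j$. Applying the
inverse of $\sigma-1$ on $K/K^p$, we can write
\[
u=w+u',\qquad w\in K^p,\qquad v(u')\geq v(u)+j-c.
\]
In particular $v(w)=v(u)=N-j$. Now $\theta_g=w\theta_\tau+u'\theta_\tau$, and $w$
commutes with $\theta_\tau$. Hence
\[
\theta_g^p=w^p\theta_\tau^p+T,\qquad\ord T\geq pN+j-c.
\]
The first term has order $pN+e<pN+j-c$. So $\ord\theta_g^p=pN+e<(p+1)N$. By
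(\ref{power}) this number is $i(g^p)$, and corollary \ref{crit} applies.
\end{proof}

\begin{theorem}\label{class}
Let $k$ be finite and assume that the conditions of theorem \ref{main} hold. Then
the Lie algebra $\g$ of the image of $G$ in $\Aut_k(K)$ is either $\Q_p$, or the
Lie algebra of trace zero elements of the quaternion division algebra over
$\Q_p$.
\end{theorem}
\begin{proof}
We may assume that $G$ acts faithfully. If $g$ is close to $1$ and has height
one, then $\log g\neq0$, and by lemma \ref{norm} the line $\Q_p\log g$ is its own
normalizer in $\g$. Let $W=\exp\mathcal L$ be an open uniform subgroup, where
$\mathcal L$ is a lattice in $\g$. Choose $\sigma\in W$ with
$i(\sigma^p)<(p+1)\,i(\sigma)$.

Suppose first that $\g$ has an abelian ideal $\mathfrak a\neq0$. Put
$A_n=\exp\big(p^n(\mathfrak a\cap\mathcal L)\big)$, and choose $g\in A_n$ with
$i(g)$ minimal. This minimum is finite, and it tends to infinity with $n$. Since
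$\mathrm{Ad}(\sigma)\equiv1$ modulo $p$ on $\mathcal L$, the commutator
$\sigma g\sigma^{-1}g^{-1}$ lies in $A_{n+1}$. It is therefore the $p$-th power of
an element of $A_n$, and its break is at least $p\,i(g)$. For large $n$, lemma
\ref{spread} shows that $g$ has height one. The line $\Q_p\log g$ is centralized
by $\mathfrak a$, so it equals $\mathfrak a$. It is then normalized by $\g$, so it
equals $\g$.

Otherwise $\g$ is semisimple. The self-normalizing line $\Q_p\log\sigma$ is a
Cartan subalgebra, so $\g$ is a form of $\mathfrak{sl}_2$. It remains to exclude
the split form. That form has a basis $X_1,X_2,X_3$ of nilpotent elements. For
large $s$, the elements $\exp(p^sX_l)$ topologically generate an open uniform
subgroup $U$. By theorem \ref{main} we have $H^*(U_n,K/K^p)=0$ for all $n$. By
proposition \ref{nec}, one of the $\exp(p^sX_l)$ has height one. But the
normalizer of $\Q_pX_l$ is a Borel subalgebra, a contradiction.
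\end{proof}

\subsection{Examples}
The examples below show in particular that both Lie algebras of theorem
\ref{class} occur.

\medskip
\noindent{\bf 1. Morava stabilizer groups.}
Let $h\geq2$ and $k\supset\F_{p^h}$. The endomorphism ring $\mathcal O$ of the
Honda formal group of height $h$ is the maximal order in a central division
algebra of dimension $h^2$ over $\Q_p$. Let $\Pi$ be a uniformizer of
$\mathcal O$. The group $S_h=\mathcal O^\times$ acts on the deformation ring
$W(k)[[u_1,\dots,u_{h-1}]]$ and preserves the ideal $(p,u_1,\dots,u_{h-2})$. So it
acts on $K=k((t))$, where $t=u_{h-1}$. This action is defined over $\F_{p^h}$, and
the centre $\Z_p^\times$ acts trivially.

Let $\omega$ be the line of invariant differentials of the universal deformation
over $K$, and let $q=p^{h-1}$. The Hasse invariant $v_{h-1}$ is an invariant
generator of $\omega^{\otimes(q-1)}$. So $\varphi(x)=x^qv_{h-1}^{-m}$ makes each
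$\omega^{\otimes m}$ an \'etale $(\varphi,S_h)$-module.

\begin{theorem}\label{morava}
Let $p$ be any prime and let $m\in\Z$.
\begin{enumerate}
\item If $h\geq3$, then
$H^*\big(U,(\Kt/K)\otimes_K\omega^{\otimes m}\big)\neq0$ for every closed pro-$p$
subgroup $U$ of $S_h$. If $U$ is uniform, the total dimensions of these groups
for the subgroups $U_n$ have no finite bound.
\item If $h=2$, these groups vanish for every open subgroup $U$ of $S_2$.
\end{enumerate}
\end{theorem}
\begin{proof}
The Lie algebra of $S_h/\Z_p^\times$ is simple of dimension $h^2-1$. For $h\geq3$
the image of $S_h$ in $\Aut_k(K)$ therefore has dimension $0$ or at least $8$. By
theorem \ref{class}, applied over $\F_{p^h}$, no element of $S_h$ has height one.
This property does not depend on $k$. Now apply theorem \ref{main} with $G=V=U$.

Let $h=2$. An element of $S_2$ acts trivially on $k[t]/t^N$ exactly when it lifts
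to the deformation over this ring. Keating \cite{Ke1} has computed the largest
such $N$ for an element of $\Z_p+\Pi^l\mathcal O$ not in
$\Z_p+\Pi^{l+1}\mathcal O$, and it is $O(p^{l/2})$. For a non-central
$\gamma\in1+p^2\mathcal O$, the element $\gamma^{p^n}$ has $l=2n+O(1)$. So $\gamma$
has height one, and theorem \ref{main} applies.
\end{proof}

\noindent{\bf 2. Fields of norms.}
Let $F$ be a finite extension of $\Q_p$ with ramification index $e$. Let $L/F$ be
a totally ramified Galois extension whose group $G$ is a $p$-adic Lie group of
dimension $d\geq1$, and let $K$ be its field of norms.

\begin{cor}
The conditions of theorem \ref{main} hold if and only if $d=1$.
\end{cor}
\begin{proof}
Let $U$ be an open normal uniform subgroup. By Sen's theorem \cite{Sen}, there is
$c$ such that $G^{ne+c}\subset U_n\subset G^{ne-c}$ for large $n$, in the upper
numbering. By \cite[\S3.3]{W2}, the group $G^x$ consists of the elements $g$ with
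$i(g)\geq\int_0^x[G:G^y]\,dy$. So for $1\neq\gamma\in U$ the break
$i(\gamma^{p^n})$ lies between two positive constant multiples of $p^{dn}$.
\end{proof}

In particular, let $L/F$ be a Lubin--Tate extension with $F\neq\Q_p$, and let
$q=\#k$. For a non-zero \'etale module $D$ over $K$, the kernel of the operator
$\psi$ is a non-zero $G$-stable $K^q$-subspace of $D$. By lemma \ref{lhs} and
proposition \ref{nec}, we have $H^*(V,D^{\psi=0})\neq0$ for every open pro-$p$
subgroup $V$. So the vanishing which identifies the $\varphi$- and $\psi$-Herr
complexes in the cyclotomic case fails for every such $D$. For these complexes in
the Lubin--Tate setting see \cite{AK} and \cite{KV}.

\medskip
\noindent{\bf Comparison with the work of Barthel et al.}
Theorem \ref{morava} shows that (\ref{van}) holds for open subgroups at height
two, where \cite{B+} obtains the strong splitting for odd $p$, and at no greater
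height. Neither a smaller uniform subgroup nor a sharper estimate can change
this.

The failure is also visible on the whole group $S_h$ after a twist. The normal
Sylow subgroup $1+\Pi\mathcal O$ has quotient $\F_{p^h}^\times$, so its cohomology
is a sum of eigenspaces for this quotient. Hence for $h\geq3$ and each $m$ there
is a character $\chi:\F_{p^h}^\times\to k^\times$ such that
\[
H^*\big(S_h,\chi\otimes(\Kt/K)\otimes_K\omega^{\otimes m}\big)\neq0.
\]
The splitting conjecture concerns only the trivial character, and we do not
determine which characters occur. What follows from our results is that a proof
of the conjecture by decompletion, for $h\geq3$, has to use the elements of order
prime to $p$ in the stabilizer group.

\begin{thebibliography}{99}

\bibitem{AB} K.~Ardakov and K.~A. Brown, \emph{Ring-theoretic properties of
Iwasawa algebras: a survey}, Doc. Math., Extra Volume Coates (2006), 7--33.

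\bibitem{AK} C.~Aribam and N.~Kwatra, \emph{Galois cohomology for Lubin--Tate
$(\varphi_q,\Gamma_{LT})$-modules over coefficient rings}, arXiv:1908.03941.

\bibitem{B+} T.~Barthel, L.~Mann, R.~Ray, T.~M. Schlank, A.~Senger, J.~Weinstein
and X.~Zhou, \emph{On the chromatic splitting conjecture in coheight 1},
arXiv:2611.27879.

\bibitem{BR} L.~Berger and S.~Rozensztajn, \emph{Super-H\"older vectors and the
field of norms}, Algebra Number Theory \textbf{19} (2025).

\bibitem{CC} F.~Cherbonnier and P.~Colmez, \emph{Repr\'esentations $p$-adiques
surconvergentes}, Invent. Math. \textbf{133} (1998), 581--611.

\bibitem{DDMS} J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann and D.~Segal,
\emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{Fo} L.~Fourquaux, \emph{Applications $\Q_p$-lin\'eaires, continues et
Galois-\'equivariantes de $\mathbb C_p$ dans lui-m\^eme}, J. Number Theory
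\textbf{129} (2009).

\bibitem{He} L.~Herr, \emph{Sur la cohomologie galoisienne des corps
$p$-adiques}, Bull. Soc. Math. France \textbf{126} (1998), 563--600.

\bibitem{Ke1} K.~Keating, \emph{Lifting endomorphisms of formal $A$-modules},
Compositio Math. \textbf{67} (1988), 211--239.

\bibitem{Ke2} K.~Keating, \emph{Wintenberger's functor for abelian extensions},
J. Th\'eor. Nombres Bordeaux \textbf{21} (2009), 665--678.

\bibitem{Ked} K.~S. Kedlaya, \emph{The Hochschild--Serre property for some
$p$-adic analytic group actions}, Ann. Math. Qu\'e. \textbf{40} (2016).

\bibitem{Ko} A.~Kontogeorgis, \emph{On the tangent space of the deformation
functor of curves with automorphisms}, Algebra Number Theory \textbf{1} (2007),
119--161.

\bibitem{KV} B.~Kupferer and O.~Venjakob, \emph{Herr-complexes in the
Lubin--Tate setting}, arXiv:2006.07895.

\bibitem{LS} F.~Laubie and M.~Sa\"{\i}ne, \emph{Ramification of some
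automorphisms of local fields}, J. Number Theory \textbf{72} (1998), 174--182.

\bibitem{La} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math.
IH\'ES \textbf{26} (1965).

\bibitem{Sen} S.~Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent.
Math. \textbf{17} (1972), 44--50.

\bibitem{Ta} J.~Tate, \emph{$p$-divisible groups}, Proceedings of a Conference
on Local Fields (Driebergen, 1966), Springer, 1967, 158--183.

\bibitem{Ve} O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra
of a $p$-adic Lie group}, J. Eur. Math. Soc. \textbf{4} (2002), 271--311.

\bibitem{W1} J.-P. Wintenberger, \emph{Extensions ab\'eliennes et groupes
d'automorphismes de corps locaux}, C. R. Acad. Sci. Paris S\'er. A \textbf{290}
(1980), 201--203.

\bibitem{W2} J.-P. Wintenberger, \emph{Le corps des normes de certaines
extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup.
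(4) \textbf{16} (1983), 59--89.

\bibitem{W3} J.-P. Wintenberger, \emph{Automorphismes des corps locaux de
caract\'eristique $p$}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004),
429--456.

\end{thebibliography}

\end{document}
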